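# The Noether inequality for surfaces having torsion of prime order at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a minimal complex surface of general type whose first homology group contains an element of prime order $p\ge 5$ satisfies $c_1^2\ge 4\chi-21/p$. The resulting bound $c_1^2\ge4\chi-4$ for $p=5$ is attained for every odd $\chi\ge3$. The bound $c_1^2\ge 4\chi-3$ for $p=7$ is also attained. We then determine the invariants of the surfaces with $c_1^2<3\chi$ and $\chi\ge2$ whose algebraic fundamental group is finite of order at least $5$. The group is $\mathbb Z/5$, the pair $(\chi,c_1^2)$ is $(2,5)$ or $(3,8)$, and both pairs occur.

## 1. Introduction

Noether's inequality $c_1^2\ge2\chi-6$ can be improved for surfaces that are not simply connected. Since Bombieri [Bo] and Reid [R1], this has been done by studying the canonical map of an unramified cover. Castelnuovo's inequality and Beauville's results on canonical maps [Be] lead in this way to bounds of slope $3$.

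The strongest results of this kind concern a minimal surface with $c_1^2<3\chi$ and finite algebraic fundamental group $G$. Mendes Lopes and Pardini [MP1] proved that $|G|\le9$. They also proved [MP2] that $c_1^2\le3\chi-2$ and $|G|\ge5$ force $c_1^2=\chi=1$. By Ciliberto–Mendes Lopes–Pardini [CMP, Theorem 1.2], the orders $8$ and $9$ force $\chi=1$. These papers leave open the orders $5$, $6$ and $7$ on the line $c_1^2=3\chi-1$, and give no bound for $\chi$ in those cases. The corresponding covers have $3p_g-4\le c_1^2\le3p_g-2$, beyond the range treated in [AK], [Ko] and [CMP]. Results of slope $4$ are known for hyperelliptic surfaces, by Xiao [X], and for surfaces of maximal Albanese dimension, by Pardini [Pa].

In this paper we show that one torsion class of prime order at least $5$ already forces slope $4$, and we find the best constant (Theorems 1 and 2). We then settle the three remaining orders (Theorem 3).

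The proof has two steps. First, we place the canonical image of the cover on a threefold of small degree. The existence of this threefold was conjectured by Reid [R2]. Near Castelnuovo's line it follows from known cases of higher Castelnuovo theory; see [H], [CMP] and [Pe]. We need a wider range, and give a proof that borrows the minimal-subset idea of Petridis [Pt] from additive combinatorics. Second, we run an equivariant minimal model program on the threefold, with half of the surface as boundary. Mella [Me] used a related program for threefolds of small degree.

Section 2 states the results and reduces Theorems 1 and 2 to the case of a birational canonical map, which is treated in Section 3. Section 4 deals with $c_1^2<3\chi$, and Section 5 gives the examples. The statement from Castelnuovo theory is proved in the Appendix.

**Notation and Terminology.** Varieties are projective over $\mathbb C$. For a surface, $c_1^2=K^2$, $p_g$, $q$ and $\chi=1-q+p_g$ have their usual meaning, and $\Phi_K$ is the canonical map. *Ruled* means birationally ruled. The symbols $\sim$ and $\equiv$ denote linear and numerical equivalence. The *exponent* of a finite group is the least common multiple of the orders of its elements.

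## 2. Statement of the main theorems

In the following three theorems, $X$ is a minimal surface of general type with invariants $c_1^2$ and $\chi$.

**Theorem 1.** *If $H_1(X,\mathbb Z)$ contains an element of prime order $p\ge5$, then $c_1^2\ge4\chi-21/p$. That is,*
$$
c_1^2\ \ge\ \begin{cases}4\chi-4&(p=5),\\ 4\chi-3&(p=7),\\ 4\chi-1&(11\le p\le19),\\ 4\chi&(p\ge23).\end{cases}
$$

**Theorem 2.** *Let $Y\to X$ be an unramified Galois cover with $q(Y)=0$, whose group $G$ has exponent at least $4$. Then $|G|\,(4\chi-c_1^2)\le21$.*

**Theorem 3.** *Assume that $c_1^2<3\chi$, that $\chi\ge2$, and that $\pi_1^{\rm alg}(X)$ is finite of order at least $5$. Then $\pi_1^{\rm alg}(X)\simeq\mathbb Z/5$, and $(\chi,c_1^2)$ is $(2,5)$ or $(3,8)$. Both cases occur.*

**Remark.** Section 5 shows that the bound for $p=5$ is attained for every odd $\chi\ge3$, and the bound for $p=7$ for $\chi=3$. Hence the constant $21$ is optimal in Theorems 1 and 2. It also shows that no constant works in Theorem 2 for exponent $2$ or $3$. We do not claim sharpness for the other pairs $(p,\chi)$.

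From now on, $Y$ is a minimal surface of general type with an action of a finite group $G$, and $N=p_g(Y)$. Consider an equivariant surjective morphism $f:\tilde Y\to T$, where $\tilde Y\to Y$ is an equivariant composite of blow-ups and $T$ is smooth. We call $f$ a *small map* in either of the following cases:

- $T$ is a ruled surface and $\deg f\le3$. We then put $e(f)=\deg f$.
- $T$ is a curve and the general fiber is connected of genus $g\le4$. We then put $e(f)=g-1$.

Thus $1\le e(f)\le3$.

**Proposition 1.** *If $K_Y^2\le4\chi(\mathcal O_Y)-22$, then $Y$ has a small map.*

To deduce the theorems we use the following lemma.

**Lemma 2.1.** *Assume that $G$ acts freely on $Y$, and let $f:\tilde Y\to T$ be a small map. If $\sigma\in G$ fixes a point $t\in T$, then the order of $\sigma$ divides $e(f)$. If $q(Y)=0$, then the exponent of $G$ divides $e(f)$.*

*Proof.* A $\sigma$-equivariant coherent sheaf on $\tilde Y$ descends to the free quotient by $\langle\sigma\rangle$. By Riemann–Roch, its Euler characteristic is divisible by the order of $\sigma$. If $T$ is a curve, apply this to the structure sheaf of the fiber over $t$. If $T$ is a surface, apply it to the sheaves $L_if^*\mathbb C(t)$; the projection formula gives
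$$\sum(-1)^i\chi(L_if^*\mathbb C(t))=\operatorname{rank}Rf_*\mathcal O_{\tilde Y}=\deg f.$$
If $q(Y)=0$, then $T$ is rational, and every $\sigma$ has a fixed point on $T$ by the holomorphic Lefschetz formula. ∎

*Proof of Theorems 1 and 2, assuming Proposition 1.* Both $K^2$ and $\chi$ are multiplied by the degree in an unramified cover. So Theorem 2 follows from Proposition 1 and Lemma 2.1.

In Theorem 1, the Néron–Severi group has an element of order $p$. Since $\operatorname{Pic}^0(X)$ is divisible, there is a line bundle $\eta$ of order $p$ with $c_1(\eta)\ne0$ in $H^2(X,\mathbb Z)$. Let $Y\to X$ be the associated cyclic cover, with group $G$. If the inequality fails, then $Y$ has a small map $\tilde Y\to T$. By Lemma 2.1, $G$ acts freely on $T$, so $T$ is not rational.

Let $T\to B$ be the identity if $T$ is a curve, and the Albanese fibration otherwise. Its fibers have $\chi(\mathcal O)=1$, so none of them is $G$-stable. Thus $G$ acts freely on $B$, and $\tilde Y\to\tilde Y/G$ is the pull-back of $B\to B/G$. The pull-back of $\eta$ to the blow-up $\tilde Y/G$ of $X$ therefore comes from a torsion bundle on a curve. This contradicts $c_1(\eta)\ne0$. ∎

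The hypothesis of Proposition 1 gives $K_Y^2\le4N-18$. For use in Section 4, we begin under the weaker assumption
$$K_Y^2\le4N-13.\tag{1}$$
Noether's inequality then gives $N\ge5$.

**Lemma 2.2.** *If (1) holds and $\Phi_{K_Y}$ is not birational, then $Y$ has a small map.*

*Proof.* Suppose that $|K_Y|$ is composed with a pencil with irreducible general member $F$. Then $K_Y^2\ge(N-1)K_YF$ and $K_YF\ge(N-1)F^2$. Hence $K_YF\le3$ and $F^2=0$, so the pencil is a $G$-invariant fibration of genus $2$.

Otherwise the canonical image $Z$ is a surface of degree at least $N-2$, and (1) gives $\deg\Phi_{K_Y}\le3$. Moreover $\deg Z\le K_Y^2/2<2N-4$. A non-degenerate surface of degree less than $2r-2$ in $\mathbb P^r$ is ruled [Be, Lemme 1.4]. So an equivariant resolution of $\Phi_{K_Y}$ is a small map. ∎

## 3. The case $\deg\Phi_{K_Y}=1$

In this section we assume that (1) holds and that $\Phi_{K_Y}$ is birational onto $Z\subset\mathbb P^{N-1}$.

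We say that a finite set $\Gamma\subset\mathbb P^{n-1}$ is in *symmetric position* if every permutation of $\Gamma$ is induced by a field automorphism of $\mathbb C$ acting on the coordinates (compare [Pe]). The next proposition is proved in the Appendix.

**Proposition 2.** *Let $n\ge3$, and let $\Gamma$ be a set of $d$ points in symmetric position spanning $\mathbb P^{n-1}$. Assume that there are non-zero constants $\lambda_p$ such that $\sum_{p\in\Gamma}\lambda_pP(p)=0$ for every cubic form $P$. Then $d\ge3n-1$. If $d\le4n-5$, then the intersection of the quadrics through $\Gamma$ has positive dimension at every point of $\Gamma$.*

**Lemma 3.1.** *The surface $Z$ lies on a $G$-stable irreducible threefold $W$ that is smooth at the general point of $Z$. Its degree $D$ satisfies $D\le K_Y^2-2N+4$.*

*Proof.* Let $\mathcal Q$ be the scheme defined by the quadrics through $Z$. Let $\Gamma=Z\cap\{h_1=h_2=0\}$, where $h_1,h_2$ are linear forms generic over a countable algebraically closed field of definition of $Z$. The monodromy group of $\Gamma$ is the full symmetric group [ACGH, Ch. III, §1]. So $\Gamma\subset\mathbb P^{N-3}$ is in symmetric position.

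On a blow-up of $Y$ resolving $\Phi_{K_Y}$, let $\phi$ be an equation of the fixed part of the canonical system. The residue theorem for the $2$-forms $\phi P/(h_1h_2)$ gives the relation required in Proposition 2. With $n=N-2$, we have $d\le K_Y^2\le4n-5$. Hence $\mathcal Q\cap\{h_1=h_2=0\}$ has positive dimension at the points of $\Gamma$, and $\mathcal Q$ has dimension at least $3$ along $Z$.

The number $h$ of conditions that $Z$ imposes on quadrics satisfies
$$h\le h^0(2K_Y)\le K_Y^2+N+1\le5N-12.\tag{2}$$
Suppose that the tangent space of $\mathcal Q$ at a general point of $Z$ has dimension at least $4$. Take general points $z_1,\dots,z_N$ of the affine cone over $Z$, and let $T_i\subset\mathbb C^N$ be the tangent space at $z_i$ to the cone over $\mathcal Q$. The quadrics through $Z$ annihilate the subspaces $z_iT_i\subset S^2\mathbb C^N$. Modulo $z_1,\dots,z_{i-1}$, the space $z_iT_i$ has dimension at least $\min(5,N-i+1)$. Summing gives $h\ge5N-10$, contrary to (2).

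So $\mathcal Q$ is smooth of dimension $3$ at the general point of $Z$. Its unique component $W$ containing $Z$ is $G$-stable, and imposes $h$ conditions on quadrics. Cutting $W$ by three general hyperplanes gives Castelnuovo's estimate
$$h\ge N+(N-1)+(N-2)+\min(D,\,2N-7).$$
By (2), the minimum is at most $K_Y^2-2N+4\le2N-9$, so it equals $D$. ∎

Let $W'\to W$ be any resolution that is an isomorphism at the general point of $Z$ and on which the strict transform $Y'$ of $Z$ is smooth. Let $H$ be the pull-back of the hyperplane class and $\Sigma$ the pull-back of a general hyperplane. Let $B\subset\Sigma$ be a general curve section, and $g$ its genus.

**Lemma 3.2.** *The divisor $H|_B$ is non-special, the surface $\Sigma$ is ruled, and*
$$(K_{W'}+H)H^2<0,\qquad(2K_{W'}+Y')H^2\le K_Y^2-4N+8.\tag{3}$$

*Proof.* We have $h^0(H|_B)\ge N-2$ and $D\le2N-9$. By Clifford's theorem $H|_B$ is non-special, so $g\le D-N+3$. Hence $K_{W'}H^2=2g-2-2D\le4-2N$. Since $Y'H^2\le K_Y^2$, this gives (3). The first inequality says that $K_\Sigma H<0$, so $\Sigma$ is ruled. ∎

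For the rest of this section we assume $K_Y^2\le4\chi(\mathcal O_Y)-22$, so that
$$(2K_{W'}+Y')H^2\le-10.\tag{4}$$
We use three known results.

- **(E)** A relatively minimal fibration $f$ whose general fiber is a smooth plane quintic satisfies $K_f^2\ge4\chi_f$ (Enokizono [E, Theorem 3.1]).
- **(P)** A $\mathbb Q$-factorial terminal Fano threefold of Picard number one has $(-K)^3\le64$ (Prokhorov [Pr1]; the Gorenstein case, recalled there, rests on Namikawa's smoothing theorem).
- **(J)** A canonical weak Fano threefold has $(-K)^3\le72$ (Jiang–Zhang–Zou [JZZ]).

**Lemma 3.3.** *Let $\bar W$ be a terminal threefold birational to $W'$, on which $Y'$ has a divisorial transform $\bar Y$. Assume that $(\bar W,\frac12\bar Y)$ is terminal. Let $\bar W\to T$ be a contraction with $\dim T\le2$ and $-K_{\bar W}$ relatively ample. Assume that $\bar Y\equiv-bK_{\bar W}$ over $T$, with $b<2$.*

i) *If $\dim T=2$, then $T$ is ruled, and $\bar Y\to T$ has degree $2b\in\{2,3\}$.*

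ii) *If $\dim T=1$, then $b\in\{4/3,\,3/2\}$, and the general fiber of $\bar Y\to T$ is connected of genus $3$ or $4$.*

iii) *If $\dim T=0$, then $b>1$ and $(2-b)(b-1)^2(-K_{\bar W})^3\ge10$.*

*Proof.* The singularities of $\bar W$ are isolated. So are those of $\bar Y$, since blowing up a singular curve would give discrepancy at most $0$. Put $L=K_{\bar W}+\bar Y$. On the minimal resolution of $\bar Y$, the pull-back of $L$ exceeds the canonical divisor by an effective divisor. So $L|_{\bar Y}$ is big. It follows that $b>1$ unless $\bar Y\to T$ is generically finite.

i) If $\bar Y$ did not dominate $T$, we would have $b=0$, which we have just excluded. The general fiber of $\bar W\to T$ is $\mathbb P^1$, so the degree is $2b<4$. Since $H$ is big, $\Sigma$ dominates $T$. Thus $T$ is ruled, and the degree is not $1$.

ii) The general fiber $\Pi$ is a smooth del Pezzo surface. It meets $\bar Y$ in a smooth ample curve of class $-bK_\Pi$, with $1<b<2$. So $K_\Pi$ is divisible, and $\Pi$ is $\mathbb P^2$ or $\mathbb P^1\times\mathbb P^1$. The curve is a plane quartic, a plane quintic, or a curve of type $(3,3)$. In the quintic case, (E) applied to the relatively minimal model gives
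$$K_Y^2\ge4\chi(\mathcal O_Y)+20(g(T)-1)\ge4\chi(\mathcal O_Y)-20,$$
contrary to our assumption.

iii) Here $L$ and $A=-(2K_{\bar W}+\bar Y)$ are ample. Choose $W'$ with a morphism $\mu:W'\to\bar W$. Since $H^2(\mathcal O_{W'})=0$, the map $H^0(K_{W'}+Y')\to H^0(K_{Y'})$ is onto. Lift the basis corresponding to the coordinates $x_i$ of $\mathbb P^{N-1}$ to sections $\psi_i$.

The sections $x_i\psi_j-x_j\psi_i$ vanish on $Y'$, so they come from $H^0(K_{W'}+H)$. This space is zero by (3). The $x_i$ have no common zero, so the ratios $\psi_i/x_i$ define a non-zero section of $K_{W'}+Y'-H$. Pushing forward to $\bar W$ and pulling back, we see that $\mu^*L-H$ is $\mathbb Q$-linearly equivalent to an effective divisor.

By terminality, $2K_{W'}+Y'+\mu^*A$ is effective. Since $\mu^*A$, $\mu^*L$ and $H$ are nef, (4) gives
$$10\le\mu^*A\cdot H^2\le AL^2=(2-b)(b-1)^2(-K_{\bar W})^3.\qquad∎$$

*Proof of Proposition 1.* By Lemma 2.2 we may assume that $\Phi_{K_Y}$ is birational. Choose $W'$ equivariantly. The pair $(W',\frac12Y')$ is terminal, and by (4) its log canonical divisor is not pseudo-effective. Run its $G$-equivariant minimal model program ([KM], [Pr2]). Every contracted divisor is uniruled, so $Y'$ is not contracted and the pair stays terminal. We arrive at a $G$-Mori fiber space $\bar W\to T$, to which Lemma 3.3 applies. If $\dim T>0$, an equivariant resolution of $\bar Y\to T$ is a small map.

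Suppose that $T$ is a point. Then $\bar Y\sim_{\mathbb Q}-bK_{\bar W}$ with $1<b<2$. Forget the group, take a small $\mathbb Q$-factorialization, and continue with the ordinary program. We reach a Mori fiber space satisfying Lemma 3.3 with the same $b$.

If its base is a point, then iii) and (P) give $10\le\frac4{27}\cdot64$, which is false. Otherwise $b\in\{4/3,3/2\}$, so $(2-b)(b-1)^2\le\frac18$. Then iii) and (J), applied to $\bar W$, give $10\le72/8$, which is also false. ∎

This completes the proof of Theorems 1 and 2.

## 4. The case $c_1^2<3\chi$

Let $X$ be as in Theorem 3. Put $G=\pi_1^{\rm alg}(X)$ and $m=|G|$, and let $Y\to X$ be the corresponding cover. Then $q(Y)=0$. The results of [MP2] and [CMP] quoted in Section 1 give $c_1^2=3\chi-1$ and $m\in\{5,6,7\}$. The exponent of $G$ is $m$, so Theorem 2 gives $m(\chi+1)\le21$. Apart from the examples of Section 5, it remains to prove the following.

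**Proposition 3.** *The case $m\in\{6,7\}$, $\chi=2$, $c_1^2=5$ does not occur.*

Assume that it does. Then $K_Y^2=5m$ and $N=2m-1$, so (1) holds. By Lemmas 2.1 and 2.2 the canonical map is birational, and Lemmas 3.1 and 3.2 apply. We keep their notation, with $W'$ chosen equivariantly.

A $G$-invariant linear system has, for each subgroup of prime order, a member pulled back from the quotient by that subgroup. As $m$ is square-free, $m$ divides $A^2$, $KA$ and $(A^2+KA)/2$ for every invariant system $|A|$ on $Y$ or on an equivariant blow-up.

In particular, $m$ divides $\deg Z$. Proposition 2 gives $\deg Z\ge3N-7>4m$, so $\deg Z=K_Y^2$. By the index theorem, $|K_Y|$ is then free from base points.

**Lemma 4.1.** *Let $|A|$ be an invariant linear system on $Y$ of positive dimension and without fixed part. Then $K_YA\ge2m$, and $K_YA\ge3m$ if $\dim|A|\ge2$. Moreover, the canonical image of a general member is not contained in a $\mathbb P^3$.*

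*Proof.* Suppose $K_YA\le2m$. The index theorem gives $A^2\le4m/5$. By divisibility, $A^2=0$ and $K_YA=2m$. So $|A|$ is composed with an invariant free rational pencil. The same equality holds for the fiber of this pencil, so $\dim|A|=1$. This proves the first two assertions.

If the last assertion fails, then $h^0(K_Y-2A)\ge N-8\ge3$. Applying the first assertion to $|A|$ and to the moving part of $|K_Y-2A|$ gives $K_Y^2\ge6m$, a contradiction. ∎

*Proof of Proposition 3.* The curve $C=Y'\cap\Sigma$ has genus $5m+1$, and $CH=5m$. It is not contained in a fiber of the ruling, so $H^1(\mathcal O_\Sigma)\to H^1(\mathcal O_C)$ is injective. By Kawamata–Viehweg vanishing, $H^1(\mathcal O_{W'})\simeq H^1(\mathcal O_\Sigma)$, so this map factors through $H^1(\mathcal O_{Y'})=0$. Hence $W'$ is regular and $\Sigma$ is rational.

Since $(H-Y')H^2<0$, we have $h^0(W',H)=N$, and so $h^0(H|_B)=N-2$. Lemmas 3.1 and 3.2 now give
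$$D=g+2m-4,\qquad g\le10-m.$$
By (3) and vanishing, restriction gives isomorphisms
$$H^0(K_{W'}+2H)\simeq H^0(K_\Sigma+H)\simeq H^0(K_B).$$
Let $\Sigma_0$ be obtained from $\Sigma$ by successively contracting the $(-1)$-curves of $H$-degree zero, and write $K_0$ for its canonical divisor. If $g\ge1$, then $K_0+H$ is effective. It is also nef, since a curve on which it is negative would be such a $(-1)$-curve.

*Case $g=0$.* The threefold $W$ has minimal degree $D\ge8$, so it is a rational normal scroll. Its unique ruling by planes cuts on $Y$ a pencil that contradicts Lemma 4.1.

*Case $g=1$.* Here $H\sim-K_0$, so $D=2m-3\le9$. Hence $m=6$, and the hyperplane section of $W$ is the third Veronese image of $\mathbb P^2$. By Scorza's classical theorem, a threefold with this hyperplane section is a cone. Projection from the vertex gives an invariant net $|A|$ on $Y$ with $K_Y-3A$ effective. This contradicts Lemma 4.1.

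*Case $g\ge2$.* We may assume that the moving part $|A|$ of $|K_{W'}+2H|$ is free. Then $AH^2=2g-2$. If $|A|$ is composed with a pencil, its fibers map to quadric surfaces, and their traces on $Y$ contradict Lemma 4.1. Hence $g\ge3$, and $A^2\ge g-2$ on $\Sigma$. Therefore
$$K_0^2=(K_0+H)^2-4(g-1)+D\ge2m-2g-2\ge2.\tag{5}$$
By Riemann–Roch, $-K_0$ is effective. Its $H$-degree is $D-2g+2<5m$, so it does not contain the image $C_0$ of $C$. Thus $x=-K_0C_0\ge0$.

The system $|A|$ restricts injectively to $Y'$, since $(A-Y')H^2<0$. By Lemma 4.1, $(K_0+H)C_0\ge AC\ge3m$, so $x\le2m$. Adjunction gives $C_0^2\ge10m+x$. By the index theorem,
$$K_0^2\le\frac{x^2}{10m+x}\le\frac m3 .$$
Together with (5), this forces $m=6$, $g=4$, $K_0^2=2$, $x=12$, and equality in the index theorem. So $C_0\equiv-6K_0$, and $C_0H=6(D-2g+2)=36$. But $C_0H=30$. ∎

## 5. Examples

Examples 2 and 3 complete the proof of Theorem 3. In Examples 1–3, $\zeta$ is a primitive fifth root of unity.

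**Example 1.** Let $a\ge2$, and let $\xi$ and $F$ be the tautological class and the fiber of $\mathbb P(\mathcal O(a)\oplus\mathcal O\oplus\mathcal O)\to\mathbb P^1$. In Cox coordinates, $|\xi|$ is spanned by $t_0^it_1^{a-i}x$, $y$ and $z$. Choose distinct $u,v\in\mathbb Z/5$ different from $0$ and $a$. The automorphism
$$(t_0,t_1;x,y,z)\mapsto(t_0,\zeta t_1;x,\zeta^uy,\zeta^vz)$$
has six fixed points. The invariant sections of $5\xi$ have no common zero, so a general one defines a smooth surface $Y$ with a free action of $\mathbb Z/5$.

We have $K_Y=(2\xi+(a-2)F)|_Y$, so $K_Y^2=40a-40$, $p_g=10a-6$ and $q=0$. The quotient is regular, with $\chi=2a-1$ and $c_1^2=4\chi-4$.

**Example 2.** Let $\mathbb Z/5$ act on $\mathbb P^4$ by $x_i\mapsto\zeta^ix_i$. The quadric $x_0^2+x_1x_4+x_2x_3=0$ meets a general invariant quintic in a smooth simply connected surface with $K^2=40$ and $\chi=15$. The action on it is free, and the quotient has $(\chi,c_1^2)=(3,8)$.

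**Example 3.** Let $\mathbb G=\mathrm{Gr}(2,5)\subset\mathbb P^9$, with the action $p_{ij}\mapsto\zeta^{i+j}p_{ij}$ for $0\le i<j\le4$. The five eigenspaces $E_k$ have dimension $2$. The orbits $O_J$ of $\prod GL(E_k)$ on $\mathbb P^9$ are indexed by the set $J\subset\mathbb Z/5$ of non-zero components, and $\dim O_J=2|J|-1$. For a general $\gamma$ in this group, put $M=\mathbb G\cap\gamma\mathbb G$. This is an equivariant version of a known Calabi–Yau threefold; see [Ka]. We apply Kleiman's transversality theorem on each orbit.

Let $|J|\le3$. After an affine permutation of the indices, $J\subset\{0,2,3\}$. The Plücker equations then include
$$p_{02}p_{34}=p_{03}p_{12}=p_{14}p_{23}+p_{12}p_{34}=0.$$
So $\dim(\mathbb G\cap O_J)\le|J|-1$, and $M$ misses $O_J$. In particular, the action on $M$ is free.

Let $|J|=4$, say with $\bar O_J=\{p_{14}=p_{23}=0\}$. A hyperplane $\alpha p_{14}+\beta p_{23}=0$ is tangent to $\mathbb G$ only if $\alpha\beta=0$, and then only along a plane. So $\mathbb G$ is transversal to $O_J$ outside a set of dimension at most $2$. Since $2+4<7$, the variety $M$ avoids this set and its translate. Hence $M$ is a smooth threefold, meeting each such $O_J$ transversally.

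A general section $Y=M\cap\{\alpha p_{14}+\beta p_{23}=0\}$ is therefore smooth and invariant. The threefold $M$ is arithmetically Cohen–Macaulay of degree $25$, with $K_M=0$. By the Lefschetz theorems of [FL, §9], $M$ and $Y$ are simply connected. Thus $K_Y^2=25$ and $p_g(Y)=9$, and the quotient has $(\chi,c_1^2)=(2,5)$.

**Example 4.** The group $\mathbb Z/7$ acts freely, with weights $(0,1,2,3)$, on the Fermat septic in $\mathbb P^3$. The quotient has $\chi=3$ and $c_1^2=9$, so $7(4\chi-c_1^2)=21$.

**Example 5.** Let $\mathbb Z/2$ or $\mathbb Z/3$ act diagonally on $(\mathbb P^1)^3$ with eight fixed points, and let $k\ge2$. A general invariant surface of tridegree $(2,4,2k)$ or $(3,3,3k)$, respectively, is regular, and the action on it is free. It has $4\chi-K^2=8k+8$ or $6k+12$. So the hypothesis on the exponent in Theorem 2 cannot be dropped.

## 6. Appendix

We prove Proposition 2. The notation here is independent of the previous sections.

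Let $V$ be the space of linear forms, and $I$ the space of quadrics through $\Gamma$. We fix coordinates for the points, so that forms define functions on $\Gamma$. For $E\subset V$ and $T\subset\Gamma$, let $E(-T)$ be the subspace vanishing on $T$. Let $I_T=I\cap V(-T)V$ be the space of quadrics in $I$ containing the span of $T$. We write $T+q$ and $T-q$ for adding and removing a point.

By symmetry, the dimension of a space constructed from a tuple of distinct points does not depend on the tuple. In particular, any $n$ points of $\Gamma$ are independent. By the cubic relation, no cubic vanishes at exactly $d-1$ points of $\Gamma$. Using products of three linear forms, we get $d\ge3n-1$. Using products of a quadric and a linear form, we get:

(∗) *A quadric vanishing at all but at most $n$ points of $\Gamma$ belongs to $I$.*

Now assume $d\le4n-5$. For $p\in\Gamma$, let $\mathcal I_p$ be the ideal generated by $I$ in the local ring of $\mathbb P^{n-1}$ at $p$. Let $[\,\cdot\,]_p$ denote the class in $\mathcal I_p/\mathfrak m_p\mathcal I_p$, normalized so that $[yQ]_p=y(p)[Q]_p$ for $y\in V$ and $Q\in I$. By Nakayama's lemma and Krull's theorem, it suffices to prove
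$$\dim[I]_p\le n-2.\tag{6}$$

Let $S\subset\Gamma$ have $n-2$ points, and put $t=\dim I_S$. Let $\mathcal C$ be the space of functions $y$ on $\Gamma\setminus S$ with $\sum\lambda_py(p)w(p)=0$ for all $w\in V(-S)V$. It contains $V$, and
$$\dim\mathcal C/V=(d-n+2)-(2n-1-t)-n\le t-2.\tag{7}$$
In particular $t\ge2$. Given a basis $s_1,s_2$ of $V(-S)$, write each $Q\in I_S$ as
$$Q=s_2u-s_1u',$$
with $u,u'\in V$ depending linearly on $Q$. The values of $u$ and $u'$ on $S$ are determined by $Q$.

**Lemma 6.1.** *Assume that $s_1$ is general, or that it vanishes at a point of $\Gamma\setminus S$. Then $t\le|S|$, and evaluating $u$ at any $t$ points of $S$ gives an isomorphism $I_S\to\mathbb C^t$. For $p\in S$, the equality $u(p)=0$ implies $u'(p)=0$, and $\dim[I_S]_p\le1$.*

*Proof.* Let $Q_1=s_2u_1-s_1u_1'$ be another element of $I_S$. The quadric $u_1u'-uu_1'$ vanishes on $\Gamma\setminus S$, so it lies in $I$ by (∗). Hence, for $p\in S$, the map $\rho_p:Q\mapsto(u(p),u'(p))$ has rank at most one. Its kernel consists of the quadrics singular at $p$, so it does not depend on the basis.

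If every $\rho_p$ kills $Q$, then $Q$ is a quadratic form in $s_1,s_2$. It is then zero, since $(s_1:s_2)$ is injective on $\Gamma\setminus S$. By symmetry, each $\rho_p$ has rank one, and any $t$ of them are independent.

Replacing $s_1$ by $s_1+cs_2$ replaces $u$ by $u+cu'$. So, up to a scalar, there is exactly one $s_1$ for which $u(p)=0$ for all $Q$. If this form vanished at one point of $\Gamma\setminus S$, then by symmetry it would vanish on $\Gamma$. So our $s_1$ is not this form. This gives all the assertions except the last, which follows from
$$uQ_1-u_1Q=s_1(u_1u'-uu_1')\in\mathfrak m_p\mathcal I_p.\qquad∎$$

**Lemma 6.2.** *Let $T\subset\Gamma$ with $1\le|T|\le n-3$, and let $q,q'$ be distinct points of $\Gamma\setminus T$. Then $[I_T]_p=[I_{T+q}]_p+[I_{T+q'}]_p$ for all $p\in T$.*

*Proof.* We argue by contradiction, in four steps.

*Step 1: set-up.* Choose $S\supset T+q$ with $|S|=n-2$ and $q'\notin S$, and write $S\setminus T=\{r_1,\dots,r_j\}$. For $p\in S$, choose $x_p\in V(-(S-p))$ with $x_p(p)=1$. Take $s_1\in V(-S)$ general, and let $\mathcal B$ be the $t$-dimensional space of the forms $u$ in Lemma 6.1.

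For $r\in S\setminus T$, apply the same lemma to $S-r+q'$, with first basis element vanishing at $r$ and second equal to $1$ at $r$. We obtain a $t$-dimensional space $\mathcal A_r\subset V(-r)$ such that
$$x_r\mathcal A_r\subset I_{S-r+q'}+V(-S)V.\tag{8}$$
The elements of $\mathcal B$ take arbitrary values at any $t$ points of $S$, and those of $\mathcal A_r$ do so at any $t$ points of $S-r+q'$. A non-zero element of either space thus has at most $t-1$ zeros on the corresponding set.

For each $p\in T$, let $\epsilon_p$ be a general functional on $I_T$ that factors through $[I_T]_p/([I_{T+q}]_p+[I_{T+q'}]_p)$. Let $\kappa\ge1$ be the dimension of their span, and $I^0\subsetneq I_T$ their common kernel. By symmetry, any $\kappa$ of them are independent.

The polar values $Q\mapsto(Q(q,p))_{p\in T}$ embed $I_T/I_{T+q}$ in $\mathbb C^T$. The subspace $I_{S-q+q'}\subset I_{T+q'}$ has image $\mathcal A_q|_T$, of dimension $\min(t,|T|)$. Hence
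$$|T|\ge t+\kappa.\tag{9}$$

*Step 2: a space of cubics.* Put
$$\mathcal J=s_1S^2V+V(-T)\,I+V\,I^0\subset S^3V.$$
We have $s_2\mathcal B\subset s_1V+I_S$, and $I^0$ contains $I_S$ and each $I_{S-r+q'}$. With (8), this gives
$$\mathcal B\,V(-S)\,V\subset\mathcal J,\qquad\mathcal B\,x_r\,\mathcal A_r\subset\mathcal J.\tag{10}$$
We claim:

(∗∗) *If $Q\in I_T$, if $y\in V$ has at most $t-1$ zeros on $T$, and if $yQ\in\mathcal J$, then $Q\in I^0$.*

Indeed, write $yQ-s_1w\in V(-T)I+VI^0$. The quadric $w$ vanishes on $\Gamma\setminus S$, so $w\in I$ by (∗). Taking classes at $p\in T$ gives $y(p)\epsilon_p(Q)=0$. By (9), more than $\kappa$ of the $\epsilon_p$ kill $Q$, so all of them do.

*Step 3: a minimal subspace.* For a subspace $\mathcal B'\subset\mathcal B$, let $\Psi(\mathcal B')$ be the dimension of the image of $\sum_{p\in S}x_p\mathcal B'(-p)$ in $S^2V/(I+s_1V)$.

If $u\in\mathcal B(-p)$, then both $x_pu$ and $x_pu'$ vanish on $S$. The cubic relation therefore shows that the function $x_pu/s_1$ on $\Gamma\setminus S$ belongs to $\mathcal C$. So division by $s_1$ maps $\sum x_p\mathcal B(-p)$ to $\mathcal C/V$, with kernel contained in $I+s_1V$. By (7), $\Psi(\mathcal B)\le t-2$.

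Choose $\mathcal B_0\subset\mathcal B$, of least dimension $t_0$, with $\Psi(\mathcal B_0)\le t_0-2$. Then
$$\Psi(\mathcal B')\ge\dim\mathcal B'-1\quad\text{for every }\mathcal B'\subsetneq\mathcal B_0.\tag{11}$$

*Step 4: a dimension estimate.* For $0\le i\le j$, put
$$\mathcal E_i=\sum_{l\le i}x_{r_l}\mathcal B_0(-r_l),\qquad\mathcal F_i=\mathcal J+\mathcal E_iV+\sum_{l\le i}x_{r_l}\mathcal B_0V(-r_l).$$
Let $e_i$ be the dimension of the image of $\mathcal E_i$ in $S^2V/(I+s_1V)$, so that $e_i\le t_0-2$. We prove by induction that
$$\dim\mathcal F_i/\mathcal J\le e_i.\tag{12}$$
This is trivial for $i=0$. Let $i\ge1$ and $r=r_i$, and put
$$\mathcal B_i=\{u\in\mathcal B_0(-r):x_ru\in\mathcal E_{i-1}+I+s_1V\}.$$
Then
$$\dim\mathcal B_i=\dim\mathcal B_0(-r)-(e_i-e_{i-1})\ge1.\tag{13}$$

First we show that $x_r\mathcal B_iV\subset\mathcal F_{i-1}$. For $u\in\mathcal B_i$, choose $Q\in I$ with $Q-x_ru\in\mathcal E_{i-1}+s_1V$. Note that $Q\in I_T$. By (10), $\mathcal A_rQ\subset\mathcal F_{i-1}$. Since $\dim\mathcal F_{i-1}/\mathcal J<t$, some non-zero $a\in\mathcal A_r$ has $aQ\in\mathcal J$. By (∗∗), $Q\in I^0$, and the inclusion follows.

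Next we show that $x_r\sum_{p\in S}x_p\mathcal B_0(-p)$ spans $\mathcal F_i/\mathcal F_{i-1}$. By (10), it suffices to consider the elements $x_rx_pu$ with $u\in\mathcal B_0$ and $p\ne r$. Fix a non-zero $u^*\in\mathcal B_i$.

- If $u^*(p)\ne0$, subtract a multiple of $u^*$ from $u$ to get $u(p)=0$. This does not change the class, by the previous paragraph.
- If $u^*(p)=0$, choose $a\in\mathcal A_r$ with $a(p)=1$ that vanishes at the other zeros of $u^*$ on $S$. The relation $x_rau\in\mathcal J$ then reduces $x_rx_pu$ to elements of the first kind.

Multiplication by $x_r$ sends $I+s_1V$ into $\mathcal J$, and sends $\sum x_p\mathcal B_i(-p)$ into $\mathcal F_{i-1}$. Therefore
$$\dim\mathcal F_i/\mathcal F_{i-1}\le\Psi(\mathcal B_0)-\Psi(\mathcal B_i).$$
The right side is zero if $\mathcal B_i=\mathcal B_0$. Otherwise, by (11) and (13), it is at most $t_0-1-\dim\mathcal B_i\le e_i-e_{i-1}$. This proves (12).

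Finally, let $Q\in I_T$ be arbitrary. Modulo $V(-S)V$, write $Q=\sum_lx_{r_l}a_l$ with $a_l\in V$. Evaluating at $r_l$ gives $a_l(r_l)=0$, so $\mathcal B_0Q\subset\mathcal F_j$. By (12), some non-zero $u\in\mathcal B_0$ has $uQ\in\mathcal J$. By (∗∗), $Q\in I^0$. Thus $I^0=I_T$, a contradiction. ∎

*End of the proof of Proposition 2.* For $p\in T$ and $|T|=n-k$, put $\nu_k=\dim[I_T]_p$. Lemma 6.1 gives $\nu_2\le1$. Both summands in Lemma 6.2 contain $[I_{T+q+q'}]_p$, so
$$\nu_k-\nu_{k-1}\le\nu_{k-1}-\nu_{k-2}\qquad(3\le k\le n-1).$$
Every difference is thus at most $1$, and $\nu_{n-1}\le n-2$. Since $I_{\{p\}}=I$, this is (6). ∎
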